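\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Om}{\Omega}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ee}{\mathbf e}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Rr}{\mathcal R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nb}{\bar n}
\newcommand{\cb}{\bar c}
\newcommand{\ub}{\bar u}
\newcommand{\reach}{\rightsquigarrow}

\begin{document}
\title{Global controllability of Keller--Segel and chemotaxis--fluid systems\\ by one boundary control}
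\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}\ \ {\small We study planar chemotaxis systems whose only control is the flux of the chemical through an arbitrarily small arc of the boundary. No cells cross the wall, the fluid satisfies the no-slip condition, and the chemical diffuses at least as fast as the cells. We prove that the Keller--Segel system is globally exactly controllable to trajectories in any positive time and for any mass. In particular, blow-up can always be prevented from the boundary. For the Keller--Segel--Navier--Stokes system, controlled on an arc that is not horizontal, we determine the closure of the reachable set and steer every initial state exactly to rest. For the model with oxygen consumption we obtain exact controllability with both biological components nonnegative. The linearized system can fail to be approximately controllable, even from the whole boundary. The missing directions are generated by the quadratic interaction of boundary layers. The global step combines Runge approximation on sets of small area with an $\eps$-regularity estimate.}

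\section{Introduction}
Many microorganisms steer by comparing concentrations of a dissolved signal. In the model of Keller and Segel \cite{KS} the cells secrete the signal themselves, and this feedback can concentrate a positive mass at one point in finite time \cite{HV}. In the model of Tuval et al.\ \cite{Tu} the signal is oxygen. Bacteria consume it, and their weight sets the surrounding liquid in motion.

An experimenter has limited access to such a system. The cells and the liquid stay in a closed container, and what can be regulated is the exchange of the chemical through a piece of the wall. We ask how much can be achieved by this single input, starting from large data.

\subsection{Setting of the problem}
Let $\Om\subset\R^2$ be smooth, bounded and connected, with outer normal $\nu$, and let $\Gamma\subset\partial\Om$ be open and nonempty. We consider
\begin{equation}\label{sys}
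\left\{\begin{aligned}
&n_t+u\cdot\nabla n=\Delta n-\Div(n\nabla c),&&\text{in }(0,T)\times\Om,\\
&c_t+u\cdot\nabla c=D\Delta c+F(n,c),&&\text{in }(0,T)\times\Om,\\
&u_t+(u\cdot\nabla)u-\mu\Delta u+\nabla p=n\ee,\quad\Div u=0,&&\text{in }(0,T)\times\Om,\\
&(\nabla n-n\nabla c)\cdot\nu=0,\quad\partial_\nu c=h\mathbf 1_\Gamma,\quad u=0,&&\text{on }(0,T)\times\partial\Om.
\end{aligned}\right.
\end{equation}
Here $n$ is the cell density, $c$ the chemical, $u$ the velocity and $h$ the scalar control. The cell diffusivity and the sensitivity are normalized to one, $\mu>0$, and $\ee\in\R^2$ is the buoyancy vector. The kinetics is production or consumption:
\[
\text{(P)}\quad F=n-\alpha c\ \ (\alpha>0),\qquad\qquad\text{(C)}\quad F=-nc.
\]
The system \emph{without fluid} consists of the first two equations with $u\equiv0$. In case (P) it is the classical Keller--Segel system. We assume throughout that
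\begin{equation}\label{hyp}
D\ge1,\qquad\text{and, if the fluid is present, }\ee\cdot\nu^\perp\not\equiv0\text{ on }\Gamma.
\end{equation}

\subsection{Previous results and main difficulties}
Guo and Zhang \cite{GZ} proved local exact controllability to trajectories of the Keller--Segel system by an interior control on the density. They point to blow-up at large mass as the reason for seeking only a local result. Chaves-Silva and Guerrero used an interior control on the chemical near constant states, without fluid in \cite{CG1} and with fluid in \cite{CG2}. Bapu \cite{Ba} obtained local null controllability from the boundary for a parabolic--elliptic model on an interval.

For fluids, global results were obtained by Coron, Marbach and Sueur \cite{CMS} under Navier conditions, and recently in \cite{HLZ,LLWZ} under the no-slip condition. The closest work, and our starting point, is that of Tao and Yang \cite{TY}. They proved small-time global exact boundary controllability for (C) in dimensions $d=2,3$, with Navier walls and with $n,c\ge0$. They use $d+2$ boundary controls, and their return flow carries the whole content of the container out through $\Gamma$. This is impossible in \eqref{sys}.

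Two difficulties arise. The first is already local. When there are fewer controls than equations, boundary controllability does not follow from interior controllability, since extending the domain produces one boundary control per equation. Even for linear parabolic systems this problem is largely open in more than one space dimension \cite{ABGT}. The known results use product geometry \cite{BBGO} or an associated wave system \cite{AL}. For \eqref{sys} the linear test can actually fail (Remark \ref{rem:lin}). We know of no earlier exact controllability result for \eqref{sys}, even a local one and even without fluid.

The second difficulty is global. A flux that changes $c$ far from $\Gamma$ in a short time creates enormous oscillating gradients. These compress the cells and may trigger the collapse that we want to prevent.

\subsection{Notations and reference trajectories}
We write $\|\cdot\|_q$ for the norm of $L^q(\Om)$, and $\Hh_q$ for the space of solenoidal $L^q$ fields tangent to $\partial\Om$. As in \cite{TY}, the state $Z=(n,c,u)$ lies in
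\[
X=L^4\times W^{1,4}\times\Hh_4.\qquad\text{For }M>0\text{ let}\quad X_M=\Big\{Z\in X:\ n\ge0,\ \int_\Om n=M\Big\}.
\]
Controls are bounded functions, and solutions are mild solutions in $C([0,T];X)$. Thus a solution on $[0,T]$ does not blow up. Proofs are written with the fluid. Without fluid, one deletes the velocity everywhere.

\begin{definition}
A \emph{reference} is a solution $\bar Z=(\nb,\cb,\ub)\in C([0,T];X_M)$ of \eqref{sys} with a flux $\bar h\in C_c^\infty([0,T]\times\Gamma)$, for instance $\bar h=0$.
\end{definition}

A reference is smooth on $(0,T]\times\overline\Om$, and $\nb>0$ there. For $u_0\in\Hh_4$, let $\Rr_T(u_0)$ be the set of values $u(T)$ of the no-slip solutions of
\begin{equation}\label{ns}
u_t+(u\cdot\nabla)u-\mu\Delta u+\nabla p=m\ee,\qquad\Div u=0,\qquad u(0)=u_0,
\end{equation}
where $m\in C([0,T];L^4)$ is any function with $m\ge0$ and $\int_\Om m(t)=M$. Clearly every solution of \eqref{sys} in $X_M$ satisfies $u(T)\in\Rr_T(u_0)$.

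\subsection{Main results}
\begin{theorem}\label{thm:app}
Assume {\rm(P)}. Let $T,M>0$ and $Z_0=(n_0,c_0,u_0)\in X_M$. The closure in $X$ of the set of states reached from $Z_0$ at time $T$ by controls $h\in C_c^\infty((0,T)\times\Gamma)$ is
\[
\big\{(n,c,u)\in X_M:\ u\in\overline{\Rr_T(u_0)}\big\}.
\]
Without fluid it is all of $X_M$.
\end{theorem}

\begin{theorem}\label{thm:exact}
Assume {\rm(P)}. Let $T,M>0$ and let $\bar Z$ be a reference of mass $M$.

{\rm(i)} Without fluid, for every $Z_0\in X_M$ there is a control such that the solution exists on $[0,T]$ and $Z(T)=\bar Z(T)$.

{\rm(ii)} With fluid, for each $t_0\in(0,T)$ there is $\eps>0$ such that the same holds for every $Z_0\in X_M$ with $\dist_{L^4}(\ub(t_0),\Rr_{t_0}(u_0))<\eps$. In particular, it holds for all $(n_0,c_0)$ if $u_0$ is close to $\ub(0)$.

{\rm(iii)} Let $n_*=M/|\Om|$. Every $Z_0\in X_M$ can be steered exactly to $(n_*,n_*/\alpha,0)$ in any time $T\ge C\log(2+\|u_0\|_2)$, with $C$ independent of $Z_0$.

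If $\bar h=0$, the control is of class $C^1$.
\end{theorem}

The next two results cover the consumption model under the constraints $n,c\ge0$.

\begin{theorem}\label{thm:loc}
Assume {\rm(P)} or {\rm(C)}. Let $\bar Z$ be a reference and $0<t_0<T$. There are $\eps_0,C>0$ with the following property. If $Z(t_0)\in X_M$ and $\|Z(t_0)-\bar Z(t_0)\|_X\le\eps\le\eps_0$, there is a control on $[t_0,T]$ such that
\[
Z(T)=\bar Z(T),\qquad\|h-\bar h\|_{C^1}+\sup_{[t_0,T]}\|Z-\bar Z\|_X\le C\eps^{1/3}.
\]
In particular, if $\cb>0$ on $[t_0,T]\times\overline\Om$ and $\eps$ is small, then $n,c\ge0$ throughout.
\end{theorem}

\begin{theorem}\label{thm:cons}
Assume {\rm(C)}, with $\Om$ convex and $D=\mu=1$. Let $M>0$ and $0\le h_*\in C_c^\infty(\Gamma)$, $h_*\ne0$. For small $\beta>0$, the flux $\beta h_*$ sustains a stationary state $Z_\beta\in X_M$ with positive biological components. Every $Z_0\in X_M$ with $c_0\ge0$ can be steered exactly to $Z_\beta$ in finite time, with $n,c\ge0$ throughout.
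\end{theorem}

\begin{remark}\label{rem:lin}
These results cannot be obtained by linearization. Let $\Om$ be the unit disc, $E(|x|)$ a radial Neumann eigenfunction of $-\Delta$ with eigenvalue $\lambda>\alpha$, and $n_*=D(\lambda-\alpha)$. Then
\[
\phi=e^{\alpha t}\Big(\frac{E}{\lambda-\alpha}+\frac{E(1)}\alpha\Big),\qquad\psi=e^{\alpha t}\big(E-E(1)\big),\qquad z=0
\]
solves the adjoint system \eqref{adj} at the rest state of (P), and $\psi=0$ on $\partial\Om$. So the linearized system is not approximately controllable at fixed mass, even for $\Gamma=\partial\Om$.
\end{remark}

\begin{remark}
A condition on the velocity is necessary in short time. By Lemma \ref{lem:u}, the set $\Rr_T(u_0)$ shrinks to $u_0$ as $T\to0$.
\end{remark}

\begin{remark}
In Theorems \ref{thm:app} and \ref{thm:exact} we have $n\ge0$, but $c$ may change sign. Adding a background $\Lambda e^{-\alpha t}$ makes $c$ positive and changes neither $n$, $u$ nor $h$. For prescribed endpoints, a sign change is in general unavoidable in short time, as in \cite{LTZ}. Indeed, without fluid, $c\ge0$ implies that $e^{(D\lambda_1+\alpha)t}\int cE_1$ is nondecreasing, where $(\lambda_1,E_1)$ is the first Dirichlet eigenpair. We do not treat dimension three, so our theorems do not contain those of \cite{TY}.
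\end{remark}

\paragraph{Main ideas of the proof.}
We first show that any function can be added to $c$ almost instantly, with little effect on $n$ and $u$. We replace it by a weakly close function supported in a connected set $W$ of small area. Runge approximation, in the spirit of \cite{J}, creates this function from $\Gamma$ while all large gradients stay in $W$. We have no bound on these gradients. However, $W$ holds little mass, and a small mass cannot collapse in the plane (compare \cite{NSS}). The coupling with $u$ is handled by a fixed point, as in \cite{FPZ}. Large potentials applied for short times, a device familiar from \cite{AS}, then move the density along Moser's flow \cite{Mo}.

For the local result we use a second order expansion, following Coron and Cr\'epeau \cite{CC}; see \cite{BM} for parabolic examples. A small oscillating flux creates boundary layers $r$ in the density and $q$ in the chemical. They die out quickly, but the current $r\nabla q$ has a nonzero average. Its moments detect successive normal derivatives of the adjoint state, much as concentrated boundary data detect a conductivity in \cite{KV}. Each moment can be given either sign, and four moments recover all the missing Cauchy data, including those of the fluid. A Carleman estimate and a separation argument give a superlinear reduction of the error, which we iterate as in \cite{LR}. Separation from a cone of quadratic effects is also used in \cite{HLZ}.

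\section{The controlled system}
\subsection{Local solvability and the velocity}
Let $A=D\Delta-\alpha$, with $\alpha=0$ in case (C). Let $S_n,S_c$ be the Neumann semigroups of $\Delta,A$, and $S_u$ the Stokes semigroup composed with the Helmholtz projection. We use the following classical bounds for $0<t\le1$. The kernels of $S_n,S_c$ satisfy
\begin{equation}\label{ker}
|\nabla^jK(t,x,x')|\le Ct^{-1-j/2}e^{-|x-x'|^2/(Ct)}\ \ (j=0,1),\qquad K(t,x,x')\ge\frac1{Ct}\ \text{ if }|x-x'|^2\le t.
\end{equation}
For $1\le r\le q\le\infty$, or $1<r\le q<\infty$ in the case of $S_u$,
\begin{equation}\label{sg}
\|S(t)f\|_q+t^{1/2}\|\nabla S(t)f\|_q+t^{1/2}\|S(t)\Div f\|_q\le Ct^{-(1/r-1/q)}\|f\|_r.
\end{equation}
Here $\Div$ is the weak divergence without boundary term, which encodes the condition on the flux of $n$. The control enters the Duhamel formula for $c$ as the source $Dh\,dS$. By \eqref{ker}, $\|S_c(t)(h\,dS)\|_{W^{1,4}}\le Ct^{-7/8}\|h\|_\infty$.

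\begin{lemma}\label{lem:wp}
For $Z_0\in X$ and bounded $h$, system \eqref{sys} has a unique maximal solution. It depends smoothly on $(Z_0,h)$, and its lifespan is bounded below in terms of $\|Z_0\|_X+\|h\|_\infty$. The set $X_M$ is invariant. If $Z_0\in X_M$ and $h\mathbf 1_\Gamma$ is smooth, then $Z$ is smooth and $n>0$ for $t>0$. If $Z_0^j\rightharpoonup Z_0$ in $X$ and $h=0$, then $Z^j(t)\to Z(t)$ in $X$ for all small $t>0$.

The first two equations are likewise well posed for prescribed $u\in C([0,T];\Hh_4)$, with continuous dependence on $u$.
\end{lemma}
\begin{proof}
The products $n\nabla c$, $nu$, $u\cdot\nabla c$, $nc$, $u\otimes u$ are bounded bilinear maps from $X$ to $L^2$. By \eqref{sg} they enter the Duhamel formulas with the integrable kernel $(t-s)^{-3/4}$, so the contraction principle applies. Mass conservation, regularity and positivity are standard. For weakly convergent data, compactness of the semigroups shows that the linear terms converge in $X$, boundedly, for each $t>0$. The singular Gronwall inequality and dominated convergence give $Z^j(t)\to Z(t)$.
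\end{proof}

\begin{lemma}\label{lem:u}
Let $q\in\{4,8\}$ and $u_0\in\Hh_q$. There is $T_1>0$ such that all solutions of \eqref{ns} with $\sup_t\|m(t)\|_1\le M$ lie in one compact convex set $\Kk\subset\{u\in C([0,T_1];\Hh_q):u(0)=u_0\}$. They satisfy $\|u(t)-S_u(t)u_0\|_q\le Ct^{1/q}$.
\end{lemma}
\begin{proof}
From \eqref{sg} and $\|v\|_\infty^2\le C\|v\|_4\|v\|_{W^{1,4}}$ we get $\|S_u(t)v\|_\infty\le Ct^{-1+1/q}\|v\|_{q'}$. By duality, $\|S_u(t)(m\ee)\|_q\le CMt^{-1+1/q}$. The contraction argument gives $T_1$ and the stated bound. The kernels remain integrable after applying the power $1/16$ of the Stokes operator. Hence $u-S_u(\cdot)u_0$ is bounded in a compactly embedded space and is uniformly H\"older continuous in time. We take for $\Kk$ the closed convex hull of the solutions.
\end{proof}

\subsection{Densities with small local mass}
Set $|f|_r=\sup_{x\in\overline\Om}\int_{\Om\cap B(x,r)}|f|$. Let $n\in C([0,t_1];L^4)$, $t_1\le1$, be a nonnegative solution of mass $M$ of
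\begin{equation}\label{fp}
n_t=\Delta n-\Div\big(n(\nabla w+B+V)\big),\qquad w(t)=\int_0^tS_c(t-s)n(s)\,ds,
\end{equation}
with zero total flux, $n(0)=n_0\in L^\infty$ and $\sup_t\|V\|_4\le L$.

\begin{lemma}\label{lem:eps}
There are $\eta_0,C>0$, depending only on $\Om,D,\alpha$, and for each $r_0>0$ a number $r_1=r_1(r_0,M,L,\|n_0\|_\infty)>0$, with the following property. Suppose that $\sup_t|n(t)|_{r_0}\le\eta_0$. Let $\rho:[0,t_1]\times\overline\Om\to(0,r_1]$ satisfy
\[
|\rho(t,x)-\rho(s,x')|\le|x-x'|+2|t-s|^{1/2},\qquad|B|\le1/\rho.
\]
Then, with $\rho=\rho(t,x)$,
\begin{equation}\label{epsreg}
|\nabla w(t,x)|\le\frac1\rho,\qquad n(t,x)\le C\|n_0\|_\infty+\frac C{\rho^2}\sup_{s\le t}|n(s)|_\rho.
\end{equation}
\end{lemma}
\begin{proof}
The function $\max_x\rho|\nabla w|$ is continuous and vanishes at $t=0$. Suppose it is at most one up to time $t$. Consider the cylinder $|x'-x|\le\rho/8$, $0\le t-s\le\rho^2/64$, $s\ge0$. There $\rho(s,x')\in[\rho/2,2\rho]$, so $|\nabla w+B|\le4/\rho$. Also $\rho^{1/2}\|V\|_4\le1$ if $r_1\le L^{-2}$. After rescaling the cylinder to unit size, the drift is therefore bounded in $L^\infty_tL^4_x$. The local $L^1$--$L^\infty$ estimate for divergence form equations with conormal boundary condition \cite[Chapter VI]{Li} gives the second inequality in \eqref{epsreg}, up to time $t$.

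Now estimate $\nabla w(t,x)$ by \eqref{ker}, taking $r_1\le r_0/2$. The cylinder contributes at most $C\rho(\|n_0\|_\infty+\eta_0\rho^{-2})$. The rest of $(0,t)\times B(x,r_0)$ contributes at most $C\eta_0/\rho$. The exterior of $B(x,r_0)$ contributes at most $CM/r_0$. Thus
\[
\rho|\nabla w|\le C\big(\eta_0+r_1^2\|n_0\|_\infty+Mr_1/r_0\big)\le\tfrac12
\]
for small $\eta_0$ and $r_1$. The lemma follows by continuity.
\end{proof}

\section{Global approximation of the chemical}
In this section and the next we assume (P). For $Z,Z'\in X_M$ we write $Z\reach Z'$ if there are times $t_j\to0$ and controls in $C_c^\infty((0,t_j)\times\Gamma)$ whose solutions start at $Z$ and satisfy $Z^j(t_j)\to Z'$ in $X$.

By Lemma \ref{lem:wp} this relation is transitive. Weak convergence of $Z^j(t_j)$ suffices, since a short free evolution makes it strong. For the same reason $\{Z':Z\reach Z'\}$ is weakly sequentially closed.

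\subsection{Runge approximation}
For $u\in C([0,\delta];\Hh_8)$ consider
\begin{equation}\label{heat}
\psi_t+u\cdot\nabla\psi=A\psi+f,\qquad\partial_\nu\psi=h,\qquad\psi(0)=0.
\end{equation}
By \eqref{sg}, if $f\in L^4((0,\delta)\times\Om)$ and $h\in C_c^\infty((0,\delta)\times\Gamma)$, then $\psi\in C([0,\delta];W^{1,4})$, and $\psi$ depends continuously on $u$ and $f$. If $f=0$, lifting $h$ shows that $\nabla\psi$ is bounded.

\begin{lemma}\label{lem:runge}
Let $W\subset\Om$ be open and connected. Suppose $W\supset\Om\cap B_0$, where $B_0$ is a disc centred on $\Gamma$ with $B_0\cap\partial\Om\subset\Gamma$. Let $g\in C_c^\infty(W)$ and $\delta,\eps>0$, and let $\Kk\subset C([0,\delta];\Hh_8)$ be compact. There is a continuous map $u\mapsto h(u)$ from $\Kk$ to a finite-dimensional subspace of $C_c^\infty((0,\delta)\times\Gamma)$ such that the solution of \eqref{heat} with $f=0$ satisfies
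\begin{equation}\label{runge}
\sup_{[0,\delta]}\|\nabla\psi\|_{L^4(\Om\setminus W)}+\|\psi(\delta)-g\|_{W^{1,4}}<\eps.
\end{equation}
\end{lemma}
\begin{proof}
Fix $u$. Let $\ell(\psi)$ be a continuous linear functional of the pair
\[
(\nabla\psi|_{\Om\setminus W},\psi(\delta))\in C([0,\delta];L^4(\Om\setminus W))\times W^{1,4}
\]
that vanishes on all solutions with $f=0$. There is $z\in L^{4/3}((0,\delta)\times\Om)$ such that $\ell(\psi)=\iint fz$ for every solution of \eqref{heat}. Extend $z$ and $u$ by zero outside $\Om$.

Each $\zeta\in C_c^\infty((0,\delta)\times(W\cup B_0))$ solves \eqref{heat} for some $f,h$, and $\ell(\zeta)=0$. Hence
\[
z_t+Az+\Div(uz)=0\quad\text{in }(0,\delta)\times(W\cup B_0).
\]
Since $u\in L^\infty_tL^8_x$ is subcritical, iterating the interior $L^p$ estimates shows that $z$ is locally bounded and locally in $L^2_tH^1_x$. Such solutions have the spatial unique continuation property \cite{KT}: if they vanish on an open subcylinder, they vanish on the whole connected cylinder over the same time interval. As $z=0$ on $B_0\setminus\overline\Om$, we get $z=0$ on $(0,\delta)\times W$.

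The function $tg/\delta$ solves \eqref{heat} with a source supported in $W$, so $\ell(tg/\delta)=0$. By the Hahn--Banach theorem, \eqref{runge} holds for some $h$. This inequality is open in $u$ and convex in $h$. A finite partition of unity on $\Kk$ gives the map.
\end{proof}

\subsection{Changing the chemical at fixed density and velocity}
\begin{proposition}\label{prop:c}
For all $(n_0,c_0,u_0)\in X_M$ and $g\in W^{1,4}$, we have $(n_0,c_0,u_0)\reach(n_0,c_0+g,u_0)$.
\end{proposition}
\begin{proof}
After a short free evolution we may assume that the initial state is smooth. By density we may assume that $g$ is smooth and $\partial_\nu g=0$. Let $\Kk$ be given by Lemma \ref{lem:u} with $q=8$. We choose parameters in the order $r_0,\eta,W,\delta,h,\rho_0$, and finally let $\eta\to0$. The constants $C$ depend on none of them. Put $t_1=\delta+\eta$, where $\delta\le\eta$, and $r=2\sqrt\eta$.

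\emph{Step 1: the control.} Fix $\zeta\in C_c^\infty(B(0,1))$ with $\int\zeta=1$, and set
\[
g_\eta(x)=\eta^{-1}\sum_{x_i}g(x_i)\,\zeta\Big(\frac{x-x_i}{\ell\sqrt\eta}\Big),
\]
the sum being over $x_i\in\ell\mathbb Z^2\cap\Om$ at distance at least $\ell$ from $\partial\Om$. Then $\|g_\eta\|_\infty\le C/\eta$, the support has area at most $C\eta$, and $g_\eta\to g$ in $(W^{1,\infty})'$ as $\ell\to0$.

For $u\in\Kk$, the propagator of \eqref{heat} with $f=h=0$ maps $L^\infty$ to $W^{1,\infty}$ with norm at most $C(t-s)^{-1/2}$, by \eqref{sg}. It maps $L^1$ to $L^\infty$ with norm at most $C(t-s)^{-1}$, by Nash's inequality. Its adjoint has the same properties. By duality it maps $(W^{1,\infty})'$ to $W^{1,\infty}$, uniformly for $t-s\ge\eta^4$. We can therefore fix $\ell$ and $\eps\le1$, independently of $\delta$ and $u$, so that the following holds. If $\|\psi(\delta)-g_\eta\|_{W^{1,4}}<\eps$, the homogeneous solution $\tilde\psi$ with $\tilde\psi(\delta)=\psi(\delta)-g$ satisfies
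\begin{equation}\label{tpsi}
\|\nabla\tilde\psi(t)\|_\infty\le\frac{C_0}{\eta\sqrt{t-\delta}}\quad(t>\delta),\qquad\|\tilde\psi(t)\|_{W^{1,\infty}}\le\eta\quad(t\ge\delta+\eta^4),
\end{equation}
with $C_0\ge1$ independent of $\eta$.

Join neighbourhoods of the discs supporting $g_\eta$ to a small set $\Om\cap B_0$ by thin channels. This gives $W$ as in Lemma \ref{lem:runge} and $d_0>0$ such that $W'=\{\dist(\cdot,W)<d_0\}$ has area at most $C\eta$. Let $h(u)$ be given by that lemma for $g_\eta$. Extend it by zero to $[0,t_1]$, and let $\psi$ be the corresponding solution. On $[\delta,t_1]$, the function $\psi^g=\psi-\tilde\psi$ starts from $g$, so $\|\psi^g-g\|_{W^{1,\infty}}\le C\eta^{3/8}$.

\emph{Step 2: decomposition of the drift.} Fix $u\in\Kk$ and solve the first two equations of \eqref{sys} with this velocity and the control $h(u)$. Write $c=\psi+w+w'$, with $w$ as in \eqref{fp} and
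\[
w'_t+u\cdot\nabla w'=Aw'-u\cdot\nabla w,\qquad\partial_\nu w'=0,\qquad w'(0)=c_0.
\]
By \eqref{sg}, $\|\nabla w\|_{12/7}\le CM$, so $\|u\cdot\nabla w\|_{24/17}\le C$. The norm of $S_c(t):L^{24/17}\to W^{1,4}$ is at most $Ct^{-23/24}$. Hence $w'(t)\to c_0$ in $W^{1,4}$ as $t\to0$, uniformly in all parameters. Thus $n$ solves \eqref{fp} with $\|V\|_4\le L$ and $L$ uniform, where
\[
(B,V)=\begin{cases}(\mathbf 1_W\nabla\psi,\ u+\nabla w'+\mathbf 1_{\Om\setminus W}\nabla\psi),&t\le\delta,\\(\nabla\tilde\psi,\ u+\nabla w'+\nabla\psi^g),&t>\delta.\end{cases}
\]
Choose $0<\rho_0\le\eta$ such that $\rho_0|B|\le1/2$ for all $u\in\Kk$. In Steps 3 and 4 we work on any initial time interval on which the solution exists and
\begin{equation}\label{boot}
|n(t)|_{r_0}\le\eta_0.
\end{equation}

\emph{Step 3: times $t\le\delta$.} Apply Lemma \ref{lem:eps} with $\rho=\min\{r_1,\rho_0+\dist(x,W)\}$. On $\{\dist(\cdot,W)\ge d_0/2\}$ it bounds $n$ and $\nabla w$ independently of $\delta,h,\rho_0$ and $u$. Let $0\le\chi\le1$ be smooth, supported in $W'$, and equal to one on $\{\dist(\cdot,W)\le d_0/2\}$. Test \eqref{fp} with $(1-\chi)\Theta$ and move all derivatives onto the test function. The interior and boundary terms involve only the region just mentioned, so
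\[
\Big|\int(n(t)-n_0)(1-\chi)\Theta\Big|\le K\delta\|\Theta\|_{C^2},
\]
with $K$ independent of $\delta,h,\rho_0,u$. Fix $\delta$ so that $K\delta\le\eta^2$. The choice $\Theta=1$ and mass conservation give $\int n(t)\chi\le C\eta$. Consequently
\begin{equation}\label{weak1}
\Big|\int(n(t)-n_0)\Theta\Big|\le C\eta\|\Theta\|_\infty+\eta^2\|\Theta\|_{C^2},\qquad|n(t)|_r\le C\eta\qquad(t\le\delta).
\end{equation}
The second bound follows from the first by taking bump functions of width $r$.

\emph{Step 4: times $\delta\le t\le t_1$.} For small $\eta$, \eqref{tpsi} allows us to apply Lemma \ref{lem:eps} again, from time zero, with
\[
\rho(t)=\rho_0+\frac{\eta}{2C_0}\sqrt{(t-\delta)_+}+\sqrt{(t-\delta-\eta^4)_+}.
\]
This function satisfies $\rho\le r$ and $\int_\delta^{t_1}dt/\rho\le Cr$. Put $m(t)=r^2+\sup_{s\le t}|n(s)|_r$ and $b=\nabla w+B+V$. The lemma gives $\|n\|_\infty\le Cm/\rho^2$. Since $|nV|_r\le Lm^{3/4}\|n\|_\infty^{1/4}$, we obtain $|nb|_r\le Cm/\rho$. Now use
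\[
S_n(r^2)n(t)=S_n(r^2+t-\delta)n(\delta)-\int_\delta^tS_n(r^2+t-s)\Div(nb)\,ds.
\]
Apply the lower bound in \eqref{ker} on the left and the upper bounds on the right. This gives
\[
m(t)\le Cm(\delta)+\frac Cr\int_\delta^t\frac m\rho\,ds,\qquad\text{hence}\qquad m(t)\le C\eta.
\]
Covering a disc of radius $r_0$ by discs of radius $r$, we find $|n(t)|_{r_0}\le Cr_0^2$ on the whole interval. Fix $r_0$ so that $Cr_0^2\le\eta_0/2$. Then \eqref{boot} persists by continuity. Since $n\le C\eta/\rho_0^2$, the solution exists on $[0,t_1]$.

\emph{Step 5: conclusion.} Send $u\in\Kk$ to the solution of \eqref{ns} with force $n\ee$. This is a continuous map of $\Kk$, restricted to $[0,t_1]$, into itself. Schauder's theorem gives a fixed point, which is a solution of \eqref{sys}.

For $t\ge\delta+\eta/2$ we have $\rho\ge\sqrt\eta/2$, so $\|n(t)\|_\infty\le C$. For earlier times $s$, \eqref{ker} gives $\|S_c(t_1-s)n(s)\|_{W^{1,\infty}}\le C\eta^{-3/2}|n(s)|_r\le C\eta^{-1/2}$. Therefore $\|w(t_1)\|_{W^{1,\infty}}\le C\sqrt\eta$, and $c(t_1)\to c_0+g$ in $W^{1,4}$ as $\eta\to0$.

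Next, $\|nb\|_1\le Cr^{-2}|nb|_r\le C/\rho$. Testing with smooth Neumann functions on $[\delta,t_1]$ and using \eqref{weak1}, we get $n(t_1)\rightharpoonup n_0$ in $L^4$. Finally, $u(t_1)\to u_0$ by compactness of $\Kk$.
\end{proof}

\section{Global approximation of the density}
\begin{lemma}\label{lem:tr}
Let $P\in C^\infty(\overline\Om)$ satisfy $\partial_\nu P=0$, and let $\Phi_s$ be the flow of $\nabla P$. Let $(n_0,0,u_0)\in X_M$, with $u_0$ smooth and zero on $\partial\Om$. Then $(n_0,0,u_0)\reach((\Phi_1)_\#n_0,0,u_0)$, where $\#$ denotes the push-forward of densities.
\end{lemma}
\begin{proof}
Let the system evolve freely for time $\eps$ from $(n_0,P/\eps,u_0)$. By Lemma \ref{lem:u}, $\|u-u_0\|_4\le C\eps^{1/4}$. The function $w=c-P/\eps$ starts from zero and solves the Neumann problem for
\[
w_t+u\cdot\nabla w=Aw+n+\eps^{-1}(AP-u_0\cdot\nabla P)-\eps^{-1}(u-u_0)\cdot\nabla P.
\]
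Since $S_c$ is bounded on $W^{1,4}$, \eqref{sg} gives $\|\nabla w\|_4\le C\eps^{-1/4}+C\eps^{1/2}\sup_t\|n\|_4$. Moreover,
\[
\frac14\frac d{dt}\int n^4+3\int n^2|\nabla n|^2=-\frac3{4\eps}\int n^4\Delta P+3\int n^3\nabla n\cdot\nabla w.
\]
Using $\|n^2\|_4^2\le C\|n^2\|_2\|n^2\|_{H^1}$, we obtain
\[
\frac d{dt}\|n\|_4^4\le C\big(\eps^{-1}+\|\nabla w\|_4^4\big)\|n\|_4^4.
\]
By continuity, for small $\eps$ the solution exists on $[0,\eps]$, with $\|n\|_4\le C$ and $\|\nabla w\|_4\le C\eps^{-1/4}$.

Test the density equation with $\Theta\circ\Phi_{1-t/\eps}$, where $\Theta\in C_c^\infty(\Om)$. The terms of order $\eps^{-1}$ cancel, so $\int n(\eps)\Theta=\int n_0\,\Theta\circ\Phi_1+O(\eps^{3/4})$. Thus $n(\eps)\rightharpoonup(\Phi_1)_\#n_0$ in $L^4$. Proposition \ref{prop:c} installs $P/\eps$ before this evolution and resets the chemical to zero after it.
\end{proof}

\begin{proposition}\label{prop:n}
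Any two states of $X_M$ with the same velocity satisfy $(n_0,c_0,u_0)\reach(n_1,c_1,u_0)$.
\end{proposition}
\begin{proof}
By a short free evolution, density and Proposition \ref{prop:c}, we may assume that $n_0,n_1$ are smooth and positive, that $u_0$ is as in Lemma \ref{lem:tr}, and that $c_0=c_1=0$. Put $n_s=(1-s)n_0+sn_1$ and solve
\[
\Div(n_s\nabla P_s)=n_0-n_1,\qquad\partial_\nu P_s=0.
\]
The flow of $\nabla P_s$, $0\le s\le1$, carries $n_0$ to $n_1$. Freeze $P_s$ on intervals of length $1/j$. The resulting flows converge uniformly as $j\to\infty$, with Jacobians bounded above and below. So the images of $n_0$ converge weakly in $L^4$ to $n_1$. Each image is attained by $j$ applications of Lemma \ref{lem:tr}.
\end{proof}

\section{Local exact controllability to a positive trajectory}
We now allow both kinetics. Fix a reference and $[a,b]\subset[t_0,T]$, with $\tau=b-a\le1$. Constants are independent of $a,b$. In this section $Z=(r,q,v)$ and $h$ denote the deviations from $\bar Z$ and $\bar h$, and $F_n,F_c$ are evaluated at the reference. The linearized system is
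\begin{equation}\label{lin}
\left\{\begin{aligned}
&r_t+v\cdot\nabla\nb=\Div\big(\nabla r-\nb\nabla q-r(\nabla\cb+\ub)\big),\\
&q_t+\ub\cdot\nabla q+v\cdot\nabla\cb=D\Delta q+F_nr+F_cq,\\
&v_t+(\ub\cdot\nabla)v+(v\cdot\nabla)\ub-\mu\Delta v+\nabla p=r\ee,\quad\Div v=0,
\end{aligned}\right.
\end{equation}
with zero total flux for $r$, $\partial_\nu q=h$ and $v=0$ on the boundary. Its adjoint, for $Y=(\phi,\psi,z)$, is
\begin{equation}\label{adj}
\left\{\begin{aligned}
&-\phi_t=\Delta\phi+(\ub+\nabla\cb)\cdot\nabla\phi+F_n\psi+\ee\cdot z,\\
&-\psi_t=D\Delta\psi+\ub\cdot\nabla\psi+F_c\psi-\Div(\nb\nabla\phi),\\
&-z_t+\nabla\pi=\mu\Delta z+(\ub\cdot\nabla)z-(\nabla\ub)^{\mathsf T}z-\phi\nabla\nb-\psi\nabla\cb,\quad\Div z=0,
\end{aligned}\right.
\end{equation}
with $\partial_\nu\phi=\partial_\nu\psi=0$ and $z=0$ on the boundary. The solution $(1,0,0)$ expresses mass conservation.

Both systems satisfy an $L^2$ energy estimate, obtained by giving a large weight to $q$, respectively to $\phi$. Together with \eqref{sg}, this shows that \eqref{lin} with $h=0$ maps $L^2$ to $X$, with norm polynomial in the inverse of the elapsed time. The generator of \eqref{adj} is smooth in time and has a fixed domain. It is sectorial, since its principal part is triangular. Duality and the usual smoothing estimates therefore give
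\begin{equation}\label{smooth}
\|\partial_t^jY(t)\|_{C^i(\overline\Om)}\le C_{ij}(t'-t)^{-j-m_i}\|Y(t')\|_{X'}\qquad(t<t'),
\end{equation}
with $m_i$ independent of $j$.

The nonlinear system reads $Z=Z^{\rm lin}+\Bb(Z,Z)$. Here $Z^{\rm lin}$ solves \eqref{lin}, and $\Bb$ is the Duhamel integral of the quadratic terms. As in Lemma \ref{lem:wp},
\begin{equation}\label{bil}
\sup_t\|\Bb(Z,Z')\|_X\le C\sup_t\big(\|Z(t)\|_X\|Z'(t)\|_X\big).
\end{equation}
With $\gamma=0$ for (P) and $\gamma=1$ for (C), duality gives
\begin{align}
\langle Z^{\rm lin}(b),Y(b)\rangle&=\langle Z(a),Y(a)\rangle+D\int_a^b\!\!\int_\Gamma h\psi,\label{dual1}\\
\langle\Bb(Z,Z)(b),Y(b)\rangle&=\int_a^b\!\!\int_\Om\big[r(\nabla q+v)\cdot\nabla\phi+qv\cdot\nabla\psi-\gamma rq\psi+v\otimes v:\nabla z\big].\label{dual2}
\end{align}

\subsection{A Carleman inequality and observability}
Fix a closed arc $\Gamma_1\subset\Gamma$, on which $\ee\cdot\nu^\perp\ne0$ if the fluid is present. Near it we use the arclength $\theta$ and the distance $y$ to the boundary as coordinates. On $\Sigma=[a,a+\tau/2]\times\Gamma_1$ define
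\[
O_0=\psi,\qquad O_1=\partial_\theta\phi,\qquad O_l=\partial_y^l\phi\quad(l=2,3,4).
\]
By \eqref{dual1}, the linearized system sees only $O_0$.

\begin{proposition}\label{prop:obs}
There is an absolute integer $J_0\ge4$ such that smooth solutions of \eqref{adj} satisfy
\[
\inf_{\xi\in\R}\|Y(a)-(\xi,0,0)\|_2\le e^{C/\tau^4}\mathcal N,\qquad\mathcal N=\sum_{l=0}^4\|O_l\|_{C^{J_0}(\Sigma)}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: Cauchy data.} Call a function on $\Sigma$ \emph{observed} if it is a linear combination, with smooth coefficients, of $(t,\theta)$-derivatives of the $O_l$. The first equation of \eqref{adj} shows that $\phi_t$ is observed. The second shows that $\partial_y^2\psi$ is observed, through $O_0,O_1,O_2$ only. Differentiating the first equation once and twice in $y$ shows that $\partial_y(\ee\cdot z)$ and $\partial_y^2(\ee\cdot z)$ are observed.

Near $\Gamma_1$ write $z=\nabla^\perp\Psi$, with $\Psi=\partial_y\Psi=0$ at $y=0$. Then $\ee\cdot z=a_1\partial_\theta\Psi+a_2\partial_y\Psi$ with $a_2\ne0$. Hence $\partial_y^2\Psi$ and $\partial_y^3\Psi$ are observed.

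Subtract a constant from $\phi$ so that it vanishes at a point of $\Sigma$, and normalize $\pi(t)$ to vanish at a point of $\Gamma_1$. The third equation expresses $\partial_\theta\pi$ through $\phi$ and observed functions. Thus, for a suitable $J_0$, the traces of $\phi,\psi,\partial_y^2\Psi,\pi$ are bounded in $C^3(\Sigma)$ by $C\mathcal N$.

\emph{Step 2: extension.} Let $\chi=\chi_1(\theta)\chi_2(y)$ be a cutoff, with $\chi_1$ supported in $\Gamma_1$ and equal to one on an open arc $\Gamma_2$, and $\chi_2=1$ near zero. Set
\[
(\tilde\phi,\tilde\psi,\tilde\pi)=(\phi,\psi,\pi)-\chi\,(\phi,\psi,\pi)|_{y=0},\qquad\tilde z=z-\tfrac12\nabla^\perp\big(\chi y^2\,\partial_y^2\Psi|_{y=0}\big).
\]
Then $\tilde Y$, $\nabla\tilde Y$ and $\tilde\pi$ vanish on $\Gamma_2$. Push a compact subarc of $\Gamma_2$ outwards to obtain a smooth domain $\OO\supset\Om$. Extend $\tilde Y,\tilde\pi$ by zero, and the coefficients smoothly. Then $\tilde Y(t)\in H^2(\OO)$ and $\tilde\pi(t)\in H^1(\OO)$. They satisfy \eqref{adj} and its boundary conditions in $\OO$, up to a source $f$ with $|f|\le C\mathcal N$. They vanish on a disc $\omega_0\subset\OO\setminus\overline\Om$.

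\emph{Step 3: weighted estimates.} This step follows \cite{FGIP} and \cite[Section 5.1]{TY}. Shift time so that $a=0$. Put $\tau'=\tau/2$ and $\vartheta=S\tau'^4/(t(\tau'-t))^4$, so that $\vartheta\ge S$ and $|\vartheta'|\le4S^{-1/4}\vartheta^{5/4}$. There is a positive $\varpi\in C^2(\overline\OO)$, equal to its maximum $\varpi_*$ on $\partial\OO$, such that the following two estimates hold for large $S$. We write $E=e^{-2\vartheta\varpi}$ and $E_*=e^{-2\vartheta\varpi_*}\le E$.

First, let $\zeta$ vanish on $(0,\tau')\times\omega_0$ and satisfy a homogeneous Dirichlet or Neumann condition. Then, for $d\in\{1,D,\mu\}$ and $j\in\{0,2\}$,
\begin{equation}\label{car1}
I_j(\zeta):=\iint E\vartheta^j\big(\vartheta^{-1}|\Delta\zeta|^2+\vartheta|\nabla\zeta|^2+\vartheta^3|\zeta|^2\big)\le C\iint E\vartheta^j|\zeta_t+d\Delta\zeta|^2,
\end{equation}
by \cite{FI}; the case $j=2$ is the case $j=0$ for $\vartheta\zeta$. Second, if $\tilde\pi=0$ on $\omega_0$ and $\Delta\tilde\pi=\Div G$, then by \cite{IP}
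\begin{equation}\label{car2}
\int_\OO E|\nabla\tilde\pi|^2\le C\vartheta\int_\OO E|G|^2+C\vartheta^{1/2}E_*\|\tilde\pi\|_{H^{1/2}(\partial\OO)}^2.
\end{equation}

Let $I=I_2(\tilde\phi)+I_0(\tilde\psi)+I_0(\tilde z)$. By \eqref{car1},
\[
I\le CS^{-1}I+C\iint E|\nabla\tilde\pi|^2+C\iint E\vartheta^2|f|^2.
\]
Since $\Div((\ub\cdot\nabla)\tilde z)=\Div((\tilde z\cdot\nabla)\ub)$, we may take $|G|\le C(|\tilde Y|+|f|)$ in \eqref{car2}. The trace of $\tilde\pi$ is bounded by $C\|\nabla\tilde\pi\|_2$, because $\tilde\pi=0$ on $\omega_0$. Maximal $L^2$ regularity for the Stokes system, applied to $\vartheta^{1/4}E_*^{1/2}\tilde z$, gives
\[
\iint\vartheta^{1/2}E_*|\nabla\tilde\pi|^2\le C\iint E_*\Big(\vartheta^{1/2}\big(|\nabla\tilde z|^2+|\tilde Y|^2+|f|^2\big)+S^{-1/2}\vartheta^3|\tilde z|^2\Big).
\]
Altogether $I\le CS^{-1/2}I+C\mathcal N^2$. Fix $S$ large. On $[\tau'/4,3\tau'/4]$ we have $E\ge e^{-C/\tau^4}$, so $\|Y(t)\|_2\le e^{C/\tau^4}\mathcal N$ at some time in this interval. The energy estimate completes the proof.
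\end{proof}

\subsection{Boundary layer profiles}
For $H\in C_c^\infty((0,\infty)\times\R)$, let $(R,Q)(t,\theta,y)$ vanish for $t\le0$ and solve
\begin{equation}\label{prof}
Q_t=D\Delta Q,\quad R_t=\Delta R-\Delta Q\quad(y>0),\qquad-\partial_yQ=-\partial_yR=H\quad(y=0).
\end{equation}
Let $G_d$ be the planar heat kernel with diffusivity $d$. Then
\[
Q=2D\,G_D*H,\qquad R=2D\,\frac{G_1-G_D}{D-1}*H,
\]
with convolution in $(t,\theta)$. Here and below, quotients by $D-1$ are understood as limits when $D=1$. If $H=\partial_t^JH_0$ with $H_0\in C_c^\infty$, then $R,Q$ and their derivatives are $O((1+t+\theta^2+y^2)^{-J-1})$. Define
\[
P_1=\theta,\qquad P_l=\frac{y^l}{l!}\quad(l=2,3,4),\qquad\mm_l(H)=\int_{y>0}R\,\nabla Q\cdot\nabla P_l\;dt\,d\theta\,dy.
\]
The next lemma is the only place where $D\ge1$ is used.

\begin{lemma}\label{lem:sign}
For $J\ge10$ and $1\le l\le4$ there are $H_l^\pm\in\partial_t^JC_c^\infty((0,\infty)\times\R)$ with $\pm\mm_l(H_l^\pm)>0$.
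\end{lemma}
\begin{proof}
Take the Fourier transform in $(t,\theta)$, with dual variables $(\omega,\xi)$. Let $\lambda=(\xi^2+i\omega/D)^{1/2}$ and $\lambda'=(\xi^2+i\omega)^{1/2}$, with positive real parts. Then
\[
\hat Q=\frac{\hat H}\lambda e^{-\lambda y},\qquad\hat R=\frac{\hat H}\lambda\cdot\frac{D(\lambda/\lambda')e^{-\lambda'y}-e^{-\lambda y}}{D-1}.
\]
By Plancherel's theorem, $\mm_l(H)$ is a positive multiple of $\int|\hat H|^2|\lambda|^{-2}\sigma_l\,d\omega\,d\xi$, where
\[
\sigma_1=\xi\operatorname{Im}T_1,\qquad\sigma_l=-\operatorname{Re}(\bar\lambda T_l)\quad(l\ge2),\qquad T_l=\frac{D(\lambda/\lambda')(\lambda'+\bar\lambda)^{-l}-(\lambda+\bar\lambda)^{-l}}{D-1}.
\]
The symbols $\sigma_l$ are even, parabolically homogeneous, and continuous away from the origin. We show that each takes both signs.

At $(\omega,\xi)=(0,1)$ we have $\sigma_l=-2^{-l}<0$ for $l\ge2$. At $(2D,0)$, put $s=\sqrt D$ and $\zeta=s+1+i(s-1)$. Then $\lambda=1+i$ and $T_l=(s\zeta^{-l}-2^{-l})/(s^2-1)$. If $s>1$, then $\varphi=\arg\zeta\in(0,\pi/4)$ and
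\[
(s^2-1)\sigma_l=2^{-l}-s|\zeta|^{-l}(\cos l\varphi-\sin l\varphi)>0\qquad(l=2,3,4).
\]
Indeed, $|\zeta|^2\ge4s\ge4$ gives $s|\zeta|^{-l}\le2^{-l}$, and $0<l\varphi<\pi$. If $s=1$, the limit is $\sigma_l=(l-1)2^{-l-1}>0$. At the same point, $\operatorname{Im}T_1=-s/((s+1)|\zeta|^2)\ne0$. So $\sigma_1(2D,\xi)$ changes sign with $\xi$.

Choose $(\omega_1,\xi_1)$, with $\omega_1\ne0$, at which $\sigma_l$ has the desired sign. Take
\[
H=\partial_t^J\big[\chi(t/L,\theta/L)\cos(\omega_1t+\xi_1\theta)\big],\qquad0\ne\chi\in C_c^\infty((0,\infty)\times\R).
\]
As $L\to\infty$, $|\hat H|^2$ concentrates at $\pm(\omega_1,\xi_1)$. The factor $\omega^{2J}$ removes the singularity at the origin. So $\mm_l(H)$ has the desired sign for large $L$.
\end{proof}

Let $(t_*,x_*)\in\Sigma$, where $x_*$ has arclength $\theta_*$. A \emph{packet} of level $l\in\{1,\dots,4\}$ and frequency $k$ is the control
\begin{equation}\label{packet}
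h=k^3H\big(k^2(t-t_*),k(\theta-\theta_*)\big),\qquad H=H_l^\pm.
\end{equation}
Put $\kappa=k^{9/10}$. The \emph{lifetime} of the packet is $[t_*,t_*+\kappa^{-2}]$. We require it to lie in $[a,a+\tau/2]$.

\begin{lemma}\label{lem:packet}
Given $N_*\ge2$, the following holds for $J$ large and then $k$ large. The solution $Z$ of \eqref{lin} with $Z(a)=0$ and control \eqref{packet} satisfies
\begin{equation}\label{decay}
\sup_t\|Z\|_X\le Ck^3,\qquad\|Z(t)\|_X\le k^{-N_*}\quad(t\ge t_*+\kappa^{-2}).
\end{equation}
Let $Y$ solve \eqref{adj}, with $\|Y(b)\|_{X'}\le1$. Suppose that $\|Y\|_{C^5([a,a+\tau/2]\times\overline\Om)}\le\Lambda$, where $\Lambda\ge1$, and that $\|O_j\|_{C^4(\Sigma)}\le\varsigma$ for all $j<l$. Then
\begin{equation}\label{asym}
\Big|k^{l-2}\langle\Bb(Z,Z)(b),Y(b)\rangle-\mm_l(H)\,(\nb O_l)(t_*,x_*)\Big|\le C\big(\Lambda k^{-1/2}+k^3\varsigma\big).
\end{equation}
\end{lemma}
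\begin{proof}
\emph{Step 1: decay.} The first bound follows from $\|h\|_\infty\le Ck^3$. For the second, use \eqref{dual1} with final time $t$ and integrate by parts $J$ times in time. The support of $h$ ends before $t-\kappa^{-2}/2$. So \eqref{smooth} gives $\|Z(t)\|_X\le Ck^{-2J}\kappa^{2J+2m_0}\le Ck^{-J/5+2m_0}$. This proves \eqref{decay}. By \eqref{bil}, the times after the lifetime contribute $O(k^{-2N_*})$ to \eqref{dual2}.

\emph{Step 2: comparison with the profile.} Let $\|\cdot\|$ be the $L^2$ norm over the lifetime and over $\Om$. Put $\varrho=1+\kappa^2|x-x_*|^2$, so that $|\nabla\varrho|\le\kappa\varrho$. Define
\[
(r^0,q^0)=k^2\big(\nb(t_*,x_*)R,\,Q\big)\big(k^2(t-t_*),k(\theta-\theta_*),ky\big),
\]
cut off at a fixed distance from $x_*$. Then $\|\varrho(r^0,q^0)\|+k^{-1}\|\varrho\nabla(r^0,q^0)\|\le C$.

Insert $(r^0,q^0,0)$ in the weak form of the first two equations of \eqref{lin}. The metric differs from the flat one by $O(y)$, and $\nb$ is Lipschitz. By \eqref{prof}, the boundary term is matched exactly. The residual on a test function $\zeta$ is therefore $\int(f_0\zeta+f_1\cdot\nabla\zeta)$, with $\|\varrho f_0\|\le Ck$ and $\|\varrho f_1\|\le C$.

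Let $\tilde r=r-r^0$ and $\tilde q=q-q^0$. Test their equations with $\varrho^2\tilde r$ and a large multiple of $\varrho^2\tilde q$. Gronwall's inequality over the time $\kappa^{-2}$ gives
\[
\kappa\|\varrho(\tilde r,\tilde q)\|+\|\varrho\nabla\tilde q\|\le C\kappa^{-1}\big(k+\|\varrho v\|\big).
\]
The energy estimate for the third equation gives $\|v\|\le C\kappa^{-2}\|r\|$. Thus $\|\varrho v\|\le C(1+\|\tilde r\|)$, and we conclude that
\begin{equation}\label{err}
\kappa\|\varrho(\tilde r,\tilde q)\|+\|\varrho\nabla\tilde q\|\le Ck/\kappa,\qquad\|v\|\le C\kappa^{-2}.
\end{equation}

\emph{Step 3: the quadratic terms.} At $(t,x_*)$, all $(\theta,y)$-derivatives of $\phi$ of orders $1,\dots,l$ are $O(\varsigma)$, except for $O_l$. Here we use $\partial_y\phi=0$ on the boundary. Extend $P_l$ smoothly outside the coordinate patch. Taylor's formula gives, during the lifetime,
\begin{gather*}
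|\nabla\phi-O_l(t_*,x_*)\nabla P_l|\le C\varsigma+C\Lambda\kappa^{-l}\varrho^2,\qquad|\nabla P_l|\le C\kappa^{1-l}\varrho^2,\\
|\psi|\le C\varsigma+C\Lambda\kappa^{1-l}\varrho^2,\qquad|\nabla\psi|\le C\varsigma+C\Lambda\kappa^{-1}\varrho.
\end{gather*}
For $l=4$, the bound on $\psi$ uses that $\partial_y^2\psi$ is observed through $O_0,O_1,O_2$. For $l\ge2$, $\nabla\phi$ obeys the same bound as $\nabla\psi$.

Multiply \eqref{dual2} by $k^{l-2}$. By \eqref{err}, the terms containing $v$ contribute $O(k\varsigma+\Lambda k^2\kappa^{-3})$. The term $rq\psi$ contributes $O(k^2\varsigma+\Lambda k^{l-2}\kappa^{1-l})$. In the remaining term, replacing $\nabla\phi$ by $O_l(t_*,x_*)\nabla P_l$ costs $O(k^3\varsigma+\Lambda k^{l-1}\kappa^{-l})$. Replacing $(r,q)$ by $(r^0,q^0)$ then costs $O(\Lambda k^l\kappa^{-l-1})$. Since $l\le4$, all these errors are allowed in \eqref{asym}. Finally, rescaling gives
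\[
k^{l-2}\iint r^0\nabla q^0\cdot\nabla P_l=\nb(t_*,x_*)\,\mm_l(H)+O(k^{-1}).\qedhere
\]
\end{proof}

We also need packets of level zero. They are given by \eqref{packet} with a fixed $H\in C_c^\infty((0,1)\times\R)$ such that $D\int H=\pm1$. By \eqref{dual1}, they satisfy
\begin{equation}\label{asym0}
\langle Z(b),Y(b)\rangle=\pm O_0(t_*,x_*)+O(\Lambda/k).
\end{equation}

\subsection{Local exact controllability of the nonlinear system}
\begin{proposition}\label{prop:step}
There are $\sigma,C_1,C>0$ with the following property. Suppose $\int r(a)=0$ and $\|Z(a)\|_X\le\eps\le e^{-C_1/\tau^4}$. Then there is $h\in C_c^\infty((a,b)\times\Gamma)$ such that the nonlinear solution exists on $[a,b]$ and
\[
\|h\|_{C^1}+\sup_{[a,b]}\|Z\|_X\le C\eps^{1/3},\qquad\|Z(b)\|_X\le\eps^{1+\sigma}.
\]
\end{proposition}
\begin{proof}
Write $\eps=\delta^N$, where the absolute integer $N$ is fixed in Step 3. We use Lemma \ref{lem:packet} with $N_*=N$. The choice of $J$ affects only constants, and none of the exponents below. Taking $C_1$ large, we may assume that each constant, each power of $1/\tau$ and each factor $e^{C/\tau^4}$ that occurs is at most $\delta^{-1/2}$.

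\emph{Step 1: a finite family of packets.} Set
\[
p_4=3,\qquad p_{l-1}=14p_l+34,\qquad d_l=\delta^{2p_l+5},\qquad k_l=d_l^{-2}.
\]
Divide $[a,a+\tau/2]$ into equal slots of length between $\delta$ and $2\delta$. Assign them cyclically to the levels $0,\dots,4$. Divide each slot of level $l$ into intervals of length between $d_l$ and $2d_l$. In each such interval, place packets of level $l$, frequency $k_l$ and both signs at the $O(d_l^{-1})$ points of a $d_l$-net of $\Gamma_1$. Each lifetime has length $d_l^{18/5}$, so all lifetimes can be taken disjoint.

Let $h_i$ be these packets, $l_i$ their levels, and $Z_i$ their linear responses. Put
\[
B_i=Z_i(b)\quad(l_i=0),\qquad B_i=k_{l_i}^{\,l_i-2}\,\Bb(Z_i,Z_i)(b)\quad(l_i\ge1).
\]

\emph{Step 2: separation.} Let $Z^{\rm f}$ solve \eqref{lin} with $h=0$ and datum $Z(a)/\eps$. We claim that there are $w_i\ge0$ with
\begin{equation}\label{cone}
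\sum_iw_i\le\delta^{-2p_0-5},\qquad\Big\|Z^{\rm f}(b)+\sum_iw_iB_i\Big\|_X\le\delta.
\end{equation}
Otherwise the Hahn--Banach theorem gives $Y(b)$ of norm one in $X'$ such that
\begin{equation}\label{sep}
-\langle Z^{\rm f}(b),Y(b)\rangle>\delta+\delta^{-2p_0-5}\max_i\langle B_i,Y(b)\rangle_+.
\end{equation}
The left side is bounded, so $\langle B_i,Y(b)\rangle\le\delta^{2p_0+4}$ for all $i$. By \eqref{smooth}, the derivatives of $Y$ up to order $\max\{2J_0,2p_0+5\}+4$ are bounded on $[a,a+\tau/2]$ by $\Lambda=\delta^{-1}$.

We show by induction on $l$ that $\|O_l\|_{C^{J_0}(\Sigma)}\le\delta^{p_l}$. Use \eqref{asym0} if $l=0$, and \eqref{asym} with $\varsigma=\delta^{p_{l-1}}$ if $l\ge1$. The errors are $O(\delta^{2p_l+4})$. Packets of both signs lie within $O(d_l)$ of every point of $\Sigma$ whose time belongs to a slot of level $l$. Since $\nb>0$, we get $|O_l|\le C\delta^{2p_l+4}$ at these points.

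Every time in $[a,a+\tau/2]$ is within $10\delta$ of such a slot. On that scale, $O_l(\cdot,\theta)$ differs from its Taylor polynomial of degree $2p_0+4$ by $O(\Lambda\delta^{2p_0+5})$. Equivalence of norms for polynomials of fixed degree extends the bound $|O_l|\le C\delta^{2p_l+4}$ to all of $\Sigma$. Interpolation gives
\[
\|O_l\|_{C^{J_0}}\le C\tau^{-J_0}\|O_l\|_{C^0}^{1/2}\|O_l\|_{C^{2J_0}}^{1/2}\le\delta^{p_l},
\]
which completes the induction.

Since $\int r(a)=0$, formula \eqref{dual1} and Proposition \ref{prop:obs} bound the left side of \eqref{sep} by $Ce^{C/\tau^4}\delta^3\le\delta$. This contradiction proves \eqref{cone}.

\emph{Step 3: the nonlinear solution.} Take $h=\sum_is_ih_i$, where
\[
s_i=\eps w_i\quad(l_i=0),\qquad s_i=\big(\eps w_ik_{l_i}^{\,l_i-2}\big)^{1/2}\quad(l_i\ge1).
\]
Then $Z^{\rm lin}=Z'+Z''$, with $Z'=\eps Z^{\rm f}+\sum_{l_i=0}s_iZ_i$ and $Z''=\sum_{l_i\ge1}s_iZ_i$. The number of packets, their frequencies and their weights are bounded by absolute powers of $1/\delta$. So there is an absolute integer $N_1$ such that
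\[
\sup_t\|Z'\|_X+\sum_{l_i=0}s_i\|h_i\|_{C^1}\le\eps\delta^{-N_1},\qquad
\sum_{l_i\ge1}s_i\big(1+\|h_i\|_{C^1}+\sup_t\|Z_i\|_X\big)\le\eps^{1/2}\delta^{-N_1}.
\]
Fix $N=6N_1+4$, so that $\eps^{1/2}\delta^{-N_1}\le\eps^{1/3}$. By \eqref{bil}, the nonlinear solution exists and has the stated size. Moreover,
\[
Z(b)=Z'(b)+Z''(b)+\Bb(Z'',Z'')(b)+O(\eps^{3/2}\delta^{-3N_1}),
\]
and the last term is $O(\eps\delta^2)$.

By \eqref{decay}, $\|Z''(b)\|_X\le\eps^{1/2}\delta^{N-N_1}\le\eps\delta^2$. Since the lifetimes are disjoint, \eqref{bil} and \eqref{decay} bound the off-diagonal part of $\Bb(Z'',Z'')$ by $C\eps\delta^{N-2N_1}$. Hence
\[
Z(b)=\eps\Big(Z^{\rm f}(b)+\sum_iw_iB_i\Big)+O(\eps\delta^2).
\]
By \eqref{cone}, $\|Z(b)\|_X\le2\eps\delta\le\eps^{1+\sigma}$ with $\sigma=1/(2N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
We may assume $T-t_0\le1$, since we can follow the reference once it is reached. Split $[t_0,T)$ into consecutive intervals of lengths $\tau_j=c(j+1)^{-2}$, $j\ge0$. Put $\epsilon_j=\eps^{(1+\sigma)^j}$. If $\eps$ is small, then $\epsilon_j\le e^{-C_1/\tau_j^4}$ for every $j$. The mass is conserved, so Proposition \ref{prop:step} applies on each interval in turn. On the $j$th interval, the deviations of the state in $X$ and of the control in $C^1$ are at most $C\epsilon_j^{1/3}$. Both therefore tend to zero as $t\to T$. The last assertion follows from Lemma \ref{lem:wp} and $W^{1,4}\subset L^\infty$.
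\end{proof}

\section{The global arguments}
\subsection{Global approximation}
\begin{proof}[Proof of Theorem \ref{thm:app}]
One inclusion follows from the definition of $\Rr_T$. For the other, let $u^m$ solve \eqref{ns} for an admissible $m$, and let $(n_1,c_1,u^m(T))\in X_M$. Put $t_i=iT/j$ and consider the following process with jumps. At $t_i$, $0\le i\le j-2$, replace $(n,c)$ by $(m(t_i),0)$. At $t_{j-1}$, replace it by $(n_1,c_1)$. Between jumps, let the system evolve freely.

Suppose that $\|u-u^m\|_4\le1$ up to some time. For large $j$, Lemma \ref{lem:wp} gives existence on each interval, and the Duhamel terms are $O(j^{-1/4})$. The set $m([0,T])$ is compact in $L^4$. So $\|n-m\|_4\to0$ uniformly before $t_{j-1}$, and $n$ is bounded in $L^4$ afterwards. Continuous dependence for \eqref{ns} gives $\sup_t\|u-u^m\|_4\to0$, which justifies the supposition. Thus the final state tends to $(n_1,c_1,u^m(T))$.

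Now fix $j$. By Proposition \ref{prop:n}, each jump can be realized by a smooth control, with any accuracy and in an arbitrarily short time. We take this time from the free interval that follows. Choosing the accuracies from the last jump to the first, and using Lemma \ref{lem:wp}, we approximate the final state at time $T$.
\end{proof}

\subsection{Global exact controllability}
\begin{proof}[Proof of Theorem \ref{thm:exact}]
Fix $t_0\in(0,T)$, let $\eps_0$ be given by Theorem \ref{thm:loc}, and take $\eps=\eps_0/2$. In cases (i) and (ii), Theorem \ref{thm:app} brings the state within $\eps_0$ of $\bar Z(t_0)$ at time $t_0$. Theorem \ref{thm:loc} completes the transfer. If $u_0$ is close to $\ub(0)$, the condition in (ii) is verified by taking $m=\nb$.

For (iii), take $t_0=T-1$. The reference is stationary, so $\eps_0$ does not depend on $T$. With $m=n_*$ the force in \eqref{ns} is a gradient, and $\|u(t)\|_2\le e^{-ct}\|u_0\|_2$. Once the $L^2$ norm is small, the $L^4$ norm is small one unit of time later. Hence the condition in (ii) holds for $T\ge C\log(2+\|u_0\|_2)$.
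\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cons}]
Let $Z_*=(M/|\Om|,0,0)$. The linearization at $Z_*$ is triangular, and is exponentially stable on perturbations of zero mass. Hence there are a time $T_2$ and a small closed ball around $Z_*$, among states of mass $M$, on which the time-$T_2$ map with flux $\beta h_*$ is a contraction into the interior of the ball for all small $\beta\ge0$. Let $Z_\beta$ be its fixed point. Small time translates of $Z_\beta$ are also fixed points, so $Z_\beta$ is stationary. The conditions $n,c\ge0$ are preserved because $\beta h_*\ge0$, and so $Z_\beta$ satisfies them. For $\beta>0$, the strong maximum principle and Hopf's lemma make both components positive on $\overline\Om$.

Starting from $Z_0$, a short smooth pulse $h\ge0$ produces a smooth state with $n,c>0$. Winkler \cite{W} proved that, in a bounded convex planar domain with $D=\mu=1$, the free solution from such a state is global and converges uniformly to $Z_*$. By \eqref{sg} it converges in $X$. When it enters the ball, we switch on the flux $\beta h_*$. The solution then converges to $Z_\beta$, with $n,c\ge0$. Theorem \ref{thm:loc} completes the transfer and preserves both signs.
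\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} A.A. Agrachev, A.V. Sarychev, Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing, Comm. Math. Phys. 265 (2006) 673--697.
\bibitem{AL} F. Alabau-Boussouira, M. L\'eautaud, Indirect controllability of locally coupled wave-type systems and applications, J. Math. Pures Appl. 99 (2013) 544--576.
\bibitem{ABGT} F. Ammar-Khodja, A. Benabdallah, M. Gonz\'alez-Burgos, L. de Teresa, Recent results on the controllability of linear coupled parabolic problems: a survey, Math. Control Relat. Fields 1 (2011) 267--306.
\bibitem{Ba} M.M. Bapu, Local null controllability of a parabolic-elliptic chemotaxis system by a Neumann boundary control, arXiv:2611.02621 (2026).
\bibitem{BM} K. Beauchard, F. Marbach, Unexpected quadratic behaviors for the small-time local null controllability of scalar-input parabolic equations, J. Math. Pures Appl. 136 (2020) 22--91.
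\bibitem{BBGO} A. Benabdallah, F. Boyer, M. Gonz\'alez-Burgos, G. Olive, Sharp estimates of the one-dimensional boundary control cost for parabolic systems and application to the $N$-dimensional boundary null controllability in cylindrical domains, SIAM J. Control Optim. 52 (2014) 2970--3001.
\bibitem{CG1} F.W. Chaves-Silva, S. Guerrero, A uniform controllability result for the Keller--Segel system, Asymptot. Anal. 92 (2015) 313--338.
\bibitem{CG2} F.W. Chaves-Silva, S. Guerrero, A controllability result for a chemotaxis--fluid model, J. Differential Equations 262 (2017) 4863--4905.
\bibitem{CC} J.-M. Coron, E. Cr\'epeau, Exact boundary controllability of a nonlinear KdV equation with critical lengths, J. Eur. Math. Soc. 6 (2004) 367--398.
\bibitem{CMS} J.-M. Coron, F. Marbach, F. Sueur, Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions, J. Eur. Math. Soc. 22 (2020) 1625--1673.
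\bibitem{FPZ} C. Fabre, J.-P. Puel, E. Zuazua, Approximate controllability of the semilinear heat equation, Proc. Roy. Soc. Edinburgh Sect. A 125 (1995) 31--61.
\bibitem{FGIP} E. Fern\'andez-Cara, S. Guerrero, O.Yu. Imanuvilov, J.-P. Puel, Local exact controllability of the Navier--Stokes system, J. Math. Pures Appl. 83 (2004) 1501--1542.
\bibitem{FI} A.V. Fursikov, O.Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.
\bibitem{GZ} B.-Z. Guo, L. Zhang, Local exact controllability to positive trajectory for parabolic system of chemotaxis, Math. Control Relat. Fields 6 (2016) 143--165; see also arXiv:1303.4581.
\bibitem{HV} M.A. Herrero, J.J.L. Vel\'azquez, A blow-up mechanism for a chemotaxis model, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 24 (1997) 633--683.
\bibitem{HLZ} F. Huang, Z. Liu, Y. Zhuo, Global controllability of the Navier--Stokes equations with no-slip walls, arXiv:2612.21185 (2026).
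\bibitem{IP} O.Yu. Imanuvilov, J.-P. Puel, Global Carleman estimates for weak solutions of elliptic nonhomogeneous Dirichlet problems, Int. Math. Res. Not. 2003, no. 16, 883--913.
\bibitem{J} B.F. Jones, Jr., An approximation theorem of Runge type for the heat equation, Proc. Amer. Math. Soc. 52 (1975) 289--292.
\bibitem{KS} E.F. Keller, L.A. Segel, Initiation of slime mold aggregation viewed as an instability, J. Theoret. Biol. 26 (1970) 399--415.
\bibitem{KT} H. Koch, D. Tataru, Carleman estimates and unique continuation for second order parabolic equations with nonsmooth coefficients, Comm. Partial Differential Equations 34 (2009) 305--366.
\bibitem{KV} R. Kohn, M. Vogelius, Determining conductivity by boundary measurements, Comm. Pure Appl. Math. 37 (1984) 289--298.
\bibitem{LR} G. Lebeau, L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, Comm. Partial Differential Equations 20 (1995) 335--356.
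\bibitem{LLWZ} J. Liao, Q. L\"u, Y. Wang, P. Zhang, Small time global controllability of Navier--Stokes equations, arXiv:2612.24492 (2026).
\bibitem{Li} G.M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.
\bibitem{LTZ} J. Loh\'eac, E. Tr\'elat, E. Zuazua, Minimal controllability time for the heat equation under unilateral state or control constraints, Math. Models Methods Appl. Sci. 27 (2017) 1587--1644.
\bibitem{Mo} J. Moser, On the volume elements on a manifold, Trans. Amer. Math. Soc. 120 (1965) 286--294.
\bibitem{NSS} T. Nagai, T. Senba, T. Suzuki, Chemotactic collapse in a parabolic system of mathematical biology, Hiroshima Math. J. 30 (2000) 463--497.
\bibitem{TY} Q. Tao, Y. Yang, Small-time global boundary controllability of chemotaxis--fluid systems under nonnegativity constraints, arXiv:2611.39578 (2026).
\bibitem{Tu} I. Tuval, L. Cisneros, C. Dombrowski, C.W. Wolgemuth, J.O. Kessler, R.E. Goldstein, Bacterial swimming and oxygen transport near contact lines, Proc. Natl. Acad. Sci. USA 102 (2005) 2277--2282.
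\bibitem{W} M. Winkler, Stabilization in a two-dimensional chemotaxis-Navier--Stokes system, Arch. Ration. Mech. Anal. 211 (2014) 455--487.
\end{thebibliography}
\end{document}
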